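# Exact Absorption Asymptotics and Boundary Exponent in a Collective Model of Subdiffusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a tagged monomer in an infinite Gaussian chain whose mean square displacement grows as $t^\alpha$, with $0<\alpha<1$, together with its scaling limit, fractional Brownian motion. Between two absorbing boundaries the survival probability is known to decay exponentially to logarithmic accuracy. We prove that the decay is not a pure exponential, but carries the universal prefactor $t^{-(1-\alpha)^2/8}$. The distribution of surviving particles converges to a stable shape, and the same function gives the dependence of the survival probability on the starting point. In the scaling limit we prove that, with one boundary or two, the stable distribution vanishes at the boundary with the exponent $\phi=2/\alpha-1$ conjectured by Zoia, Rosso and Majumdar. The derivation represents the trajectory as a network of springs, in which confinement decouples distant times. It also gives the sharp small-ball asymptotics of fractional Brownian motion in the supremum norm for every Hurst index below $1/2$.

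## I. Introduction

A coordinate coupled to many slowly relaxing modes remembers its past, and its mean square displacement often grows as $t^\alpha$ with $\alpha<1$. If the modes are linear, the free motion is Gaussian and easily described. Absorbing boundaries make the problem much harder, since there is no diffusion equation on which to impose a boundary condition.

Amitai, Kantor and Kardar [1], extending Ref. [2], studied this problem numerically for a monomer in a Gaussian chain with tunable $\alpha$. Near a single boundary they found an absorption probability density function (PDF) $Q(t)\sim t^{-1-\theta}$, with $\theta$ tentatively close to $\alpha/2$. Between two boundaries they observed exponential decay, and a stable shape for the distribution of survivors. In both geometries this distribution vanished at the boundary as $x^\phi$, with $\phi$ roughly $1/\alpha$. They cautioned that these exponents might suffer from systematic errors.

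The scaling limit of the monomer is fractional Brownian motion (fBm) with Hurst index $H=\alpha/2$. For fBm the value $\theta=1-\alpha/2$, advocated by Krug *et al.* [3], was proved by Molchan [4]. Recently Mönch [5], and Hashorva and Novikov [6], showed that the survival probability is asymptotic to a constant times $t^{-\theta}$.

Less is known about the other observations. Zoia *et al.* [7] proposed $\phi=2\theta/\alpha$ from scaling arguments. This is supported by first-order perturbation theory around Brownian motion [8] and by simulations [9], but we know of no proof in either geometry. For two boundaries, the strongest rigorous result we know is that of Li and Linde [10]: the survival probability $S(t)$ of a particle started at the center obeys $\ln S(t)=-\lambda t+o(t)$. Sharp asymptotics are available when the boundaries are replaced by a constraint on the $L^2$ norm of the path [11]. That is a spectral problem, and its methods do not apply to absorption.

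In this work we settle these questions for all $0<\alpha<1$. Let $p(x,t|y)$ be the PDF for finding an unabsorbed particle at $x$ at time $t$, if it started at $y$. For fBm we prove the following.

1. With boundaries at $0$ and $L$ there are a rate $\lambda>0$ and a bounded positive function $h$ such that, as $t\to\infty$ and uniformly in $0<x,y<L$,
$$p(x,t|y)=h(x)h(y)\,t^{-\gamma}e^{-\lambda t}\left[1+O(t^{-\alpha})\right],\qquad \gamma=\frac{(1-\alpha)^2}{8}. \tag{1}$$
Both $S(t)$ and $Q(t)$ have this time dependence.

2. With one boundary or two, the normalized PDF of the survivors has a limiting shape. At a small distance $x$ from a boundary this shape is asymptotic to a positive constant times $x^\phi$, where
$$\phi=2/\alpha-1. \tag{2}$$

Equation (1) also holds for the monomer itself, with relative error $o(1)$, for any $L$ and with absorption tested at the multiples of any fixed time step. For standard fBm $B_H$ with $H<1/2$ it gives, as $\varepsilon\to0$,
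$$\mathrm{Prob}\Big\{\max_{0\le t\le1}|B_H(t)|\le\varepsilon\Big\}=A_H\,\varepsilon^{(1-2H)^2/(8H)}\,e^{-\lambda_H\varepsilon^{-1/H}}\left[1+O(\varepsilon^2)\right], \tag{3}$$
with positive constants $A_H$ and $\lambda_H$.

In Sec. II we write the weight of a trajectory as the Boltzmann weight of a network of springs with nonnegative stiffnesses. For fBm this positivity is due to Eisenbaum [12], and it was applied to the single-boundary problem in Ref. [5]. Between two boundaries the interaction across a long stretch of time is then small, much as in Ruelle's treatment of one-dimensional lattice gases [13]. The power $t^{-\gamma}$ comes entirely from the normalization of the weight. We derive Eqs. (1)–(3) in Sec. III, and discuss their bearing on earlier simulations in Sec. IV.

## II. Model

### A. Tagged monomer and its scaling limit

In the model of Ref. [1], a Rouse mode of wavenumber $q$ relaxes at the rate $r(q)=r_0q^{z-2}\sin^2(q/2)$, where $z=1/\alpha>1$. The chain has $N$ monomers and bond length $b$, and it starts in equilibrium. The diffusion constant of its center of mass is proportional to $N^{1-z}$. For $N\to\infty$ the position $X(t)$ of the central monomer is therefore a Gaussian process with centered stationary increments and
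$$\sigma^2(t)\equiv\langle[X(t)-X(0)]^2\rangle=\frac{b^2}{2\pi}\int_0^\pi\frac{1-e^{-r(q)t}}{\sin^2(q/2)}\,dq. \tag{4}$$

Substituting $q=kt^{-\alpha}$ and using dominated convergence, we see that $\sigma^2(t)/t^\alpha$ is bounded and has a positive limit as $t\to\infty$. By Kolmogorov's tightness criterion, the rescaled trajectories converge in distribution to fBm. We treat two cases together:

- **(i)** The monomer of Eq. (4), with absorption tested at the multiples of a fixed step $\delta$.
- **(ii)** Fractional Brownian motion, $\sigma^2(t)=t^\alpha$, with absorption tested continuously.

Both are superpositions of relaxing modes with nonnegative weights,
$$\sigma^2(t)=\int_0^\infty(1-e^{-rt})\,\mu(dr), \tag{5}$$
where $\mu(dr)=\alpha r^{-1-\alpha}dr/\Gamma(1-\alpha)$ in case (ii).

The particle is absorbed when it is found outside $[0,L]$. We write $S(t|y)=\int p(x,t|y)\,dx$ and, in case (ii), $Q=-\partial_tS$. A subscript $+$ denotes a single boundary, $L=\infty$. The letter $K$ denotes constants that may change from line to line. They depend on $\alpha$, and in case (i) also on $b$, $r_0$ and $\delta$, but on nothing else.

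In case (ii), $p$ is the free Gaussian PDF multiplied by the probability that the path with prescribed end points stays in $[0,L]$. Let $p_\delta$ be the same quantity with tests only at multiples of $\delta$. For rational $t$ and $\delta=1/k!$ the grids are nested, and continuity of the paths gives $p_\delta\downarrow p$ as $k\to\infty$. All limits $\delta\to0$ are taken in this way.

The function $p$ is positive for $0<x,y<L$. Indeed, the conditional mean of the path lies between $x$ and $y$, and a centered continuous Gaussian process has positive probability of staying uniformly small. By Prékopa's theorem that marginals of log-concave functions are log-concave [14], $p_\delta$ is log-concave in $(x,y,L)$. Hence $p$ and $S$ are log-concave, and thus continuous, in these variables. By self-similarity they are continuous in $t$ as well.

### B. The trajectory as a network of springs

Put $X_j=X(j\delta)$. For a finitely supported real sequence $a_j$ let $\hat a(\omega)=\sum_ja_je^{ij\omega}$. If $\sum_ja_j=0$, Eq. (5) gives
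$$\mathrm{var}\Big(\sum_ja_jX_j\Big)=-\frac12\sum_{j,k}a_ja_k\,\sigma^2(|j-k|\delta)=\int_{-\pi}^{\pi}\frac{d\omega}{2\pi}\,|\hat a|^2s(\omega), \tag{6}$$
where
$$s(\omega)=\int\frac{\sinh(r\delta)\,\mu(dr)}{\xi^2+4\sinh^2(r\delta/2)},\qquad \xi=2\left|\sin\frac\omega2\right|. \tag{7}$$
We separate the singularity at $\omega=0$ by writing
$$s(\omega)=\delta^\alpha\,\xi^{-1-\alpha}e^{V(\omega)}. \tag{8}$$

In both cases $V$ is continuous, and its Fourier coefficients satisfy $\|V\|^2\equiv\sum_{k\ge1}k|V_k|^2<\infty$. In case (ii) this follows from the standard form $s\propto\delta^\alpha\sum_k|\omega+2\pi k|^{-1-\alpha}$, which shows that $V$ is continuously differentiable and *independent of $\delta$*.

In case (i), put $v=2\sinh(r\delta/2)$, so that $s=\int\nu(dv)/(\xi^2+v^2)$ with a finite measure $\nu$. Expansion at small $q$ gives $\nu([0,v])=cv^{1-\alpha}+O(v^{1+\alpha})$ with $c>0$, so the remainder is at most $Kv$ for all $v>0$. Integrating by parts,
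$$s=\int_0^\infty\frac{2v\,\nu([0,v])}{(\xi^2+v^2)^2}\,dv=c'\xi^{-1-\alpha}+s_1(\xi),$$
where $c'>0$, $|s_1|\le K/\xi$ and $|s_1'|\le K/\xi^2$. Thus $V$ is continuous and $|V'|\le K|\omega|^{\alpha-1}$. Some power of $|V'|$ greater than one is integrable, and the Hausdorff–Young and Hölder inequalities give $\|V\|<\infty$.

Equation (7) makes $s$ a Stieltjes function of $\xi^2$. The reciprocal of such a function is a complete Bernstein function (Ref. [15], Theorem 7.3). This means that
$$\frac1s=c_0+c_1\xi^2+\int_0^\infty\frac{\xi^2}{\xi^2+v}\,\tilde\nu(dv)$$
with $c_0,c_1,\tilde\nu\ge0$. Here $c_0=0$, since $s$ diverges at $\omega=0$. Moreover, $v/(\xi^2+v)$ is the Fourier transform of a two-sided geometric probability distribution. It follows that $1/s=2\sum_{k\ge1}J_k(1-\cos k\omega)$ with all $J_k\ge0$. For finitely supported $g$ we define the energy
$$\mathcal E(g)=\int_{-\pi}^{\pi}\frac{d\omega}{2\pi}\,\frac{|\hat g|^2}{s}=\sum_{i<j}J_{j-i}(g_i-g_j)^2. \tag{9}$$

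For a finite set $\Omega$ of grid times, let $\mathcal E_\Omega(f)$ be the infimum of $\mathcal E(g)$ over all $g$ that agree with $f$ on $\Omega$. This is a quadratic form in $f$. For $a$ supported in $\Omega$ its Legendre transform is
$$\sup_f\,[2a\cdot f-\mathcal E_\Omega(f)]=\sup_g\,[2a\cdot g-\mathcal E(g)]=\int\frac{d\omega}{2\pi}|\hat a|^2s.$$
The last equality follows by completing the square, and approximating $\hat a\min(s,m)$ by trigonometric polynomials with $m\to\infty$.

The result equals the variance (6) if $\sum a_j=0$, and is infinite otherwise. Hence $e^{-\mathcal E_\Omega/2}$ is the Gaussian weight of the positions at the times $\Omega$, and $\mathcal E_\Omega$ vanishes exactly on constants.

By Eq. (9), $\mathcal E_\Omega(|f|)\le\mathcal E_\Omega(f)$. Taking $f_i=1$, $f_j=-1$ and $f=0$ elsewhere shows that the off-diagonal matrix elements of $\mathcal E_\Omega$ are nonpositive. Therefore
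$$\mathcal E_\Omega(f)=\sum_{i<j}\kappa^\Omega_{ij}(f_i-f_j)^2,\qquad\kappa^\Omega_{ij}=\kappa^\Omega_{ji}\ge0. \tag{10}$$
The energy of a subset of $\Omega$ is obtained by minimizing over the omitted positions.

For $\Omega=\{0,\dots,n\}$, the joint PDF of $X_1,\dots,X_n$ given $X_0=f_0$ is
$$(2\pi)^{-n/2}D_n^{-1/2}\,e^{-\mathcal E_\Omega(f)/2}, \tag{11}$$
where $D_n$ is the determinant of the covariance matrix of $n$ successive increments. This weight is invariant under time reversal, so $p(x,t|y)=p(y,t|x)$.

Since $\kappa_{ij}\ge0$, the weight multiplied by any nonnegative single-site factors is multivariate totally positive of order two (log-supermodular). We use three standard properties of such densities [16]. Increasing functions are positively correlated (the FKG inequality). Marginals are again totally positive. Conditional averages of increasing functions are nondecreasing in the conditioned coordinates.

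Apply the last two properties to paths constrained to be nonnegative up to time $t$, and let $\delta\to0$. In case (ii) this gives:

- **(a)** $p_+(x,t|y)\,p_+(x',t|y')\ge p_+(x,t|y')\,p_+(x',t|y)$ for $x\le x'$ and $y\le y'$.
- **(b)** The ratio $p/p_+$ is nonincreasing in $x$ and $y$, and $S/S_+$ is nonincreasing in $y$. Both are conditional probabilities of staying below $L$.
- **(c)** For $t'>t$, the ratio $S_+(t'|y)/S_+(t|y)$ is nondecreasing in $y$.

### C. Normalization of the weight

Let $D_n[f]$ be the $n\times n$ Toeplitz determinant with symbol $f$, and put $d=(1-\alpha)/2$. By Eqs. (6) and (8), $D_n=\delta^{\alpha n}D_n[\xi^{2d}e^V]$. We shall show that
$$D_n=G^n\,n^{d^2}\,[B+o(1)],\qquad G=\delta^\alpha e^{V_0}, \tag{12}$$
where $0<B<\infty$. Note that $d^2=2\gamma$. In case (ii) the sequence $D_n/G^n$ does not depend on $\delta$.

Equation (12) is a Fisher–Hartwig formula. Since our $V$ may have a cusp, we derive it from three classical facts [17,18], by an approximation in the spirit of Johansson [19]:

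1. Heine's formula expresses $D_n[f]$ as the integral of $\prod_{j=1}^nf(\omega_j)$ against a positive measure that does not depend on $f$.
2. For real continuous $W$, the sequence $e^{-nW_0}D_n[e^W]$ increases to $e^{\|W\|^2}$ (the strong Szegő theorem).
3. For a real trigonometric polynomial $W$, the sequence $n^{-d^2}e^{-nW_0}D_n[\xi^{2d}e^W]$ has a finite positive limit (Widom's theorem).

Consider real continuous $W$ with $W_0=0$ and finite norm $\|W\|+\max|W|$. Define
$$\Xi_n(W)=\ln\big(D_n[\xi^{2d}e^W]/D_n[\xi^{2d}]\big).$$
By Heine's formula $\Xi_n$ is convex, and $D_n[f]$ is monotone in $f$.

Take $n\ge2$ and $\beta=1-1/n$. We have $\xi^2\le\beta^{-1}|1-\beta e^{i\omega}|^2$. The function $\ln|1-\beta e^{i\omega}|^{2}$ has mean zero and Fourier coefficients $-\beta^k/k$ for $k\ge1$. The second fact then gives
$$D_n[\xi^{2d}e^W]\le\beta^{-nd}\exp\sum_{k\ge1}k\Big|W_k-\frac{d\beta^k}{k}\Big|^2\le4^d\,n^{d^2}e^{\|W\|^2+d\max|W|}. \tag{13}$$
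In the last step we used $1-\beta^2\ge1/n$, and the fact that $2\,\mathrm{Re}\sum_{k\ge1}W_k\beta^k$ is a Poisson average of $W$.

Equation (13) and the third fact with $W=0$ bound $\Xi_n$ from above on every ball, uniformly in $n$. Convexity gives the lower bound $\Xi_n(W)\ge-\Xi_n(-W)$. Being convex and uniformly bounded on balls, the $\Xi_n$ are uniformly Lipschitz on balls. They converge on trigonometric polynomials, which are dense because Fejér means converge in our norm. Hence they converge for every $W$, and $W=V-V_0$ gives Eq. (12).

### D. Decoupling of distant times

Let $A$, $M$ and $C$ be three successive blocks of grid times, with $A$ and $C$ at least a time $\ell=m\delta$ apart. We denote unions by juxtaposition, and write $\kappa_{ij}$ for $\kappa^{AMC}_{ij}$. Let $\Lambda$ be the $M\times M$ block of the matrix of $\mathcal E_{AMC}$. It is positive definite with nonpositive off-diagonal elements, so $\Lambda^{-1}$ has nonnegative elements. Minimizing over the positions in $M$ gives, for $i\in A$ and $j\in C$,
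$$\kappa^{AC}_{ij}=\kappa_{ij}+\sum_{k,l\in M}\kappa_{ik}(\Lambda^{-1})_{kl}\,\kappa_{lj}\ \ge\ \kappa_{ij}. \tag{14}$$

The total stiffness $\sum_{i\in A,j\in C}\kappa^{AC}_{ij}$ is the energy $\mathcal E_{AC}$ of the configuration equal to $0$ on $A$ and $1$ on $C$. We bound it with a trial sequence $g$ that rises linearly in $m$ steps across the gap, equals $1$ through $C$, and returns to $0$ in $m$ further steps. This sequence has $\xi|\hat g|\le2\min(1,\pi/m|\omega|)$. Equations (8) and (9) then give
$$\sum_{i\in A,\,j\in C}\kappa^{AC}_{ij}\le K\delta^{-\alpha}\int_0^\infty\omega^{\alpha-1}\min\big(1,(m\omega)^{-2}\big)\,d\omega\le K\ell^{-\alpha}. \tag{15}$$
This bound is independent of the lengths of $A$ and $C$, and in case (ii) also of $\delta$. It has two consequences for confined trajectories.

*The energy is nearly Markovian.* If all positions lie in $[0,L]$, then
$$\big|\mathcal E_{AMC}+\mathcal E_M-\mathcal E_{AM}-\mathcal E_{MC}\big|\le KL^2\ell^{-\alpha}. \tag{16}$$
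To see this, remove from $\mathcal E_{AMC}$ the springs joining $A$ to $C$, and recompute the other three energies by minimization. The minimizations over $A$ and over $C$ are now independent, so the combination in Eq. (16) vanishes. With or without these springs, each minimization may be restricted to $[0,L]$, since truncating positions to this interval stretches no spring. By Eqs. (14) and (15), the removal changes each of the four terms by at most $KL^2\ell^{-\alpha}$.

*The confined partition function nearly factorizes.* There are positive functions $w_A$ and $w_C$ such that, for positions in $[0,L]$,
$$w(f_A,f_C)\equiv\int_{[0,L]^M}e^{-\mathcal E_{AMC}/2}\,df_M=w_A(f_A)\,w_C(f_C)\,e^{O(L^2\ell^{-\alpha})}. \tag{17}$$
The constant implied by $O(L^2\ell^{-\alpha})$ is of the type $K$. To prove Eq. (17), differentiate under the integral. For $i\in A$ and $j\in C$,
$$\frac{\partial^2\ln w}{\partial f_i\,\partial f_j}=\kappa_{ij}+\sum_{k,l\in M}\kappa_{ik}\Sigma_{kl}\,\kappa_{lj}, \tag{18}$$
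where $\Sigma$ is the covariance matrix of the confined positions in $M$.

Replace the hard constraint on each $f_k$ by the weight $e^{-U(f_k)}$, with $U(x)=U_0\,\mathrm{dist}(x,[0,L])^2$. Integration by parts gives
$$(\Lambda\Sigma)_{kl}+\mathrm{cov}\big(U'(f_k),f_l\big)=\delta_{kl}.$$
Since $U'$ is nondecreasing, the FKG inequality shows that this covariance and $\Sigma_{kl}$ are both nonnegative. Multiplying by $\Lambda^{-1}$ yields $0\le\Sigma_{kl}\le(\Lambda^{-1})_{kl}$, and this persists as $U_0\to\infty$. (Such bounds are familiar from the work of Helffer and Sjöstrand [20].)

Comparison with Eq. (14) shows that the derivative (18) lies between $0$ and $\kappa_{ij}^{AC}$. Integrating $\partial_u\partial_v\ln w(uf_A,vf_C)$ over $0\le u,v\le1$ and using Eq. (15), we find
$$0\le\ln\frac{w(f_A,f_C)\,w(0,0)}{w(f_A,0)\,w(0,f_C)}\le KL^2\ell^{-\alpha},$$
which proves Eq. (17).

## III. Results

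We first derive Eq. (1). Split a grid interval of duration $t=t_1+3\ell+t_2$ into the blocks
$$A=[-t_1,0),\quad M_1=[0,\ell],\quad M_2=(\ell,2\ell),\quad M_3=[2\ell,3\ell],\quad C=(3\ell,3\ell+t_2],$$
and put $M=M_1M_2M_3$. Apply Eq. (16) to the triple $(A,M_1,M_2M_3C)$, and then to $(M_1M_2,M_3,C)$. For confined trajectories this gives
$$\mathcal E_{AMC}=(\mathcal E_{AM_1}-\mathcal E_{M_1})+\mathcal E_M+(\mathcal E_{M_3C}-\mathcal E_{M_3})+O(L^2\ell^{-\alpha}).$$

Apart from the error, only $\mathcal E_M$ involves the positions in $M_2$. By Eq. (17), integrating over them leaves a function of the positions in $M_1$ times a function of those in $M_3$. The remaining integrals then separate, as does the factor $(2\pi G)^{-n/2}$, where $n=t/\delta$. From Eq. (11) we obtain
$$\Phi(x,t|y)\equiv\ln\big[(D_n/G^n)^{1/2}p_\delta(x,t|y)\big]=\Phi_1(y,t_1)+\Phi_2(x,t_2)+O(L^2\ell^{-\alpha}). \tag{19}$$
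The functions $\Phi_1$ and $\Phi_2$ also depend on $\ell$, $L$ and $\delta$.

For $t\ge12\delta$ we can choose $\ell$ between $t/6$ and $t/4$. Keeping $\ell$ fixed, increase $t_1$ by $u\ge0$, or $t_2$ by $v\ge0$, or both. The unknown functions cancel in the combination
$$\big|\Phi(x,t|y)+\Phi(x',t+u+v|y')-\Phi(x',t+v|y)-\Phi(x,t+u|y')\big|\le\epsilon(t), \tag{20}$$
where $\epsilon(t)=KL^2t^{-\alpha}$.

In case (ii) we now let $\delta\to0$. By Eq. (12), $(D_n/G^n)^{1/2}$ is asymptotic to $B^{1/2}\delta^{-\gamma}t^\gamma$, and the factor $B^{1/2}\delta^{-\gamma}$ cancels in Eq. (20). Thus Eq. (20) holds in continuous time with
$$\Phi(x,t|y)=\ln\,[\,t^\gamma p(x,t|y)\,].$$
This is first obtained for rational times, and extends by continuity to all $t>0$ and $u,v\ge0$. An inequality of the same four-term type, in logarithmic time, is used for a single boundary in Ref. [6].

Let $x_*=L/2$ and $\psi(t)=\Phi(x_*,t|x_*)$. We specialize Eq. (20) in three ways.

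1. Put all four positions at $x_*$. At fixed $t$, the function $\psi_t(u)=\psi(t+u)-\psi(t)$ is then additive up to an error $\epsilon=\epsilon(t)$. That is, $\psi_t+\epsilon$ is subadditive and $\psi_t-\epsilon$ is superadditive. By Fekete's lemma $\psi(u)/u$ has a limit $-\lambda$, and
$$\sup_{u>0}\frac{\psi_t(u)-\epsilon}{u}=-\lambda=\inf_{u>0}\frac{\psi_t(u)+\epsilon}{u}.$$
Hence $\lambda$ is finite and $|\psi_t(u)+\lambda u|\le\epsilon(t)$ for all $u$. By the Cauchy criterion, $\psi(t)+\lambda t$ lies within $\epsilon(t)$ of a limit $\psi_\infty$.

2. Put $x'=y=y'=x_*$ and $v=0$. Then $\Phi(x,t|x_*)-\psi(t)$ changes by at most $\epsilon(t)$ at all later times. It therefore lies within $\epsilon(t)$ of a limit $\Delta(x)$.

3. Put $x'=y'=x_*$ and $u=v=0$. By time reversal, $\Phi(x,t|y)$ lies within $\epsilon(t)$ of $\Phi(x,t|x_*)+\Phi(y,t|x_*)-\psi(t)$.

With $h=e^{\Delta+\psi_\infty/2}$, these statements combine to give
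$$\big|\Phi(x,t|y)-\ln[h(x)h(y)e^{-\lambda t}]\big|\le4\epsilon(t). \tag{21}$$
In case (ii) this is Eq. (1). In case (i), Eqs. (12) and (21) give Eq. (1) with relative error $o(1)$, after a constant is absorbed into $h$.

The function $h$ is bounded because $p$ never exceeds the free Gaussian PDF. To see that $\lambda>0$, sample the path with any fixed step. Given the earlier samples, the next one is Gaussian with variance $D_n/D_{n-1}\to G>0$. Its probability of landing in $[0,L]$ is bounded away from one, so $S$ decays at least exponentially.

### A. Absorption time distribution

#### 1. Single absorbing boundary

In case (ii), self-similarity gives $S_+(t|y)=F(yt^{-\alpha/2})$ with $F(y)=S_+(1|y)$. The one result on persistence that we take from the literature is
$$F(y)=[c_\alpha+o(1)]\,y^{2/\alpha-1}\quad(y\to0),\qquad0<c_\alpha<\infty. \tag{22}$$
This is Theorem B of Ref. [5], and is also contained in Theorem 1.1 of Ref. [6]. It concerns the dependence on the *initial* position. Relating it to the *final* position is the task of Sec. III B.

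Equation (22) may be differentiated. By property (c), the increments of the continuous function $v\mapsto\ln F(e^v)$ are nonincreasing, so this function is concave. Its slope therefore tends to $2/\alpha-1$ as $v\to-\infty$. It follows that
$$Q_+(t|y)=[\theta c_\alpha+o(1)]\,y^{2/\alpha-1}\,t^{-1-\theta},\qquad\theta=1-\alpha/2. \tag{23}$$
Here and below, either one-sided derivative may be used to define $Q$.

#### 2. Two absorbing boundaries

Since the error in Eq. (1) is uniform, we may integrate over $x$. In case (ii),
$$S(t|y)=h(y)\Big(\int_0^Lh\,dx\Big)\,t^{-\gamma}e^{-\lambda t}\,e^{O(L^2t^{-\alpha})}. \tag{24}$$
Taking $L=2$, $y=1$ and $t=\varepsilon^{-1/H}$ gives Eq. (3).

To obtain $Q$, put $\eta=t^{-\alpha/2}$. Then $S(t|y)$ equals the survival probability at time $1$ for starting point $\eta y$ and width $\eta L$. By Sec. II A, $\ln S$ is concave in $\eta$. Its one-sided derivatives therefore lie between the slopes of the chords to $\eta(t-1)$ and $\eta(t+1)$. Along these chords $\ln S$ changes by $\pm\lambda+O(t^{-\alpha})$, while $\eta$ changes by $\mp\eta'(t)[1+O(1/t)]$. Hence
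$$Q(t|y)=\lambda S(t|y)\left[1+O(t^{-\alpha})\right]. \tag{25}$$

In case (i), Eq. (24) holds with relative error $o(1)$. The probability of absorption at time $t$ is then $S(t-\delta)-S(t)=[e^{\lambda\delta}-1+o(1)]S(t)$. The exponent $\gamma$ is the same for all $L$, $b$, $r_0$ and $\delta$.

### B. Long-time distribution of particle position

#### 1. Single absorbing boundary

In case (ii), write $p_1(x,y)=p_+(x,1|y)$. The normalized PDF of the scaled position $\rho=xt^{-\alpha/2}$ is $p_1(\rho,y_t)/F(y_t)$, where $y_t=yt^{-\alpha/2}$. Long times thus correspond to a starting point that approaches the boundary. For $0<y\le1$ define
$$\chi(x,y)=\frac{p_1(x,y)\,p_1(1,1)}{p_1(x,1)\,p_1(1,y)}. \tag{26}$$

By property (a), $\chi$ is monotone in $y$ for every $x$, and $\chi\le1$ for $x\ge1$. For $x\le1$ we have $\chi\ge1$, and $\chi$ is nonincreasing in both arguments.

The function $\chi$ is also bounded on the square $0<x,y\le1$. To see this, add a second boundary at $L=2$. By property (b), $p/p_+$ on this square lies between its positive value at $x=y=1$ and $1$. The ratio (26) formed from $p$ is bounded by Eq. (17), applied with $A$ and $C$ the two end times. That bound is uniform in $\delta$, so it survives the continuum limit.

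Consequently the limit $\chi(x,0)$ as $y\to0$ exists and is bounded. As $x\to0$ it tends monotonically to a finite value $\chi_0\ge1$. By dominated convergence, as $y\to0$,
$$\frac{F(y)}{p_1(1,y)}=\int_0^\infty\chi(x,y)\,\frac{p_1(x,1)}{p_1(1,1)}\,dx\longrightarrow I,\qquad0<I<\infty. \tag{27}$$
The scaled PDF therefore converges to the normalized function
$$R(\rho)=\frac{\chi(\rho,0)\,p_1(\rho,1)}{I\,p_1(1,1)}.$$
By time reversal $p_1(\rho,1)=p_1(1,\rho)$, which by Eq. (27) is asymptotic to $F(\rho)/I$. Equation (22) now gives
$$R(\rho)=\Big[\frac{\chi_0\,c_\alpha}{I^2\,p_1(1,1)}+o(1)\Big]\rho^{\,2/\alpha-1}\qquad(\rho\to0). \tag{28}$$
This proves Eq. (2) for a single boundary.

#### 2. Two absorbing boundaries

The determinant cancels when $p$ is normalized. In both cases, Eq. (21) thus gives
$$\frac{p(x,t|y)}{S(t|y)}=P(x)\,e^{O(L^2t^{-\alpha})},\qquad P(x)=\frac{h(x)}{\int_0^Lh\,dx}. \tag{29}$$
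The survivors approach a stable shape that does not depend on the starting point, and the relative error is uniform all the way to the boundaries. The shape is symmetric about $L/2$ and log-concave, since $p(x,t|x_*)$ is. By Eq. (24), the long-time survival probability from $y$ is proportional to $P(y)$.

The last observation determines the boundary exponent in case (ii). Fix $t$. By property (b), $S(t|y)/S_+(t|y)$ has a limit in $(0,1]$ as $y\to0$. By Eq. (22), $S(t|y)/y^{2/\alpha-1}$ then has a finite positive limit.

Equation (24) now shows that the upper and lower limits of $h(y)/y^{2/\alpha-1}$ are finite and positive, and that their ratio is at most $e^{KL^2t^{-\alpha}}$. These limits do not depend on $t$, so letting $t\to\infty$ shows that they coincide. Hence
$$P(x)=[c_L+o(1)]\,x^{2/\alpha-1}\quad(x\to0),\qquad0<c_L<\infty, \tag{30}$$
which proves Eq. (2) for two boundaries.

Finally, the stable distribution of $x/L$ for the monomer converges weakly to that of fBm on $[0,1]$ as $L\to\infty$. Define $T$ by $\sigma^2(T)=L^2$, start at $L/2$, and consider the grid time nearest to $\tau T$. At fixed $\tau$, the distribution of survivors converges to that of fBm by Sec. II A. Paths that touch a boundary without crossing it do not affect this limit, because continuity of $S$ in $(y,L)$ gives them zero probability. By Eq. (29), both distributions lie within a factor $e^{K\tau^{-\alpha}}$ of their stable forms, uniformly in large $L$. Letting $\tau\to\infty$ completes the argument.

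## IV. Discussion

### A. Comparison with simulations and translocation

The exponent $\gamma$ is small. It equals $1/32$ for Rouse dynamics ($\alpha=1/2$) and $1/200$ for $\alpha=0.8$. Equation (1) is therefore consistent with the straight semilogarithmic plots of Ref. [1]. At $\alpha=1$ the formula gives $\gamma=0$, as it should for normal diffusion. The same combination appears in the $L^2$ small-ball probability of Ref. [11]. Its prefactor $\varepsilon^{[(H-1/2)^2+1]/(2H)}$ is that of Eq. (3) multiplied by $\varepsilon^{1/(2H)}$, a factor already present for Brownian motion.

Reference [1] compared the monomer at $\alpha=0.8$ with the translocation coordinate of a two-dimensional self-avoiding polymer. It reported $\phi\approx1.2$ for the former, against $\phi\approx1.44$ for the latter [21]. Equation (30) gives exactly $\phi=3/2$ in the scaling limit of the monomer. This is close to the translocation value, as anticipated in Ref. [7].

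The difference between the two fitted exponents thus does not by itself distinguish the processes. A plausible cause of the lower value, which we have not quantified, is the normal diffusion of the monomer over distances of order $b$ in an interval only $16b$ wide. Our results do not show that translocation is itself described by fBm.

### B. Summary

For every $0<\alpha<1$, a subdiffuser of this class between two absorbing boundaries has a factorized long-time propagator, even though its motion is not Markovian. Memory changes the result for normal diffusion in two ways that we have determined exactly. The exponential decay acquires the factor $t^{-(1-\alpha)^2/8}$. In the scaling limit, the linear vanishing at a boundary is replaced by $x^{2/\alpha-1}$, for one boundary as well as two.

Equations (1), (3), (25) and (29) use no result on persistence. The recent theorem (22) enters only Eqs. (23), (28) and (30). If it is replaced by Molchan's estimate $F(y)=y^{2/\alpha-1+o(1)}$ [4], the same arguments still give $\phi=2/\alpha-1$, without the limiting amplitudes.

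Several questions remain open. We have no closed form for $\lambda$ or $h$, and we do not claim that the error $O(t^{-\alpha})$ is optimal. For the unscaled monomer we have treated an arbitrary fixed time step, but not continuous testing at fixed $L/b$. For superdiffusion the mode representation (5) and the positivity of the springs both fail, so an extension to $\alpha>1$ will need a different argument.
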